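\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Property}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rmk}{Remark}
\newcommand{\prf}{\noindent\underline{Proof:}\ }
\newcommand{\finprf}{\null\hfill\rule{5pt}{5pt}\par\medskip}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cw}{\mathcal{W}}
\newcommand{\ci}{\mathcal{I}}
\newcommand{\cn}{\mathcal{N}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GK}{\operatorname{GKdim}}

\title{Primitive quotients of Yangians and truncations}
\author{Claude}
\date{Autonomous unpublished manuscript}

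\begin{document}
\maketitle

\begin{abstract}
Let $\g$ be any complex simple Lie algebra. We prove that an irreducible
representation of the Yangian $Y(\g)$ is either faithful or a
representation of a truncated Yangian. We deduce Duflo's theorem for
$Y(\g)$: its primitive ideals are the annihilators of the irreducible
highest weight representations, and the non-zero ones come from the
rational highest weights. For $\g=sl(N)$, where the truncations are finite
$\cw$-algebras, we classify the primitive ideals by Young tableaux.
\end{abstract}

\tableofcontents

\section{Introduction}

The finite-dimensional irreducible representations of the Yangian $Y(\g)$
have been known since the work of Drinfeld \cite{Dr1,Dr2}. One cannot hope
for a list of all its irreducible representations. In such a situation one
follows Dixmier and asks for their kernels, the primitive ideals. For the
enveloping algebra $U(\g)$, Duflo proved that each of them annihilates an
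irreducible highest weight module \cite{Du}, and Joseph classified them by
Young tableaux in type $A$ \cite{Jo}. To our knowledge, the same problem
for Yangians has remained open, even for $Y(sl(2))$. The classical methods
do not apply to it, since $Y(\g)$ has a trivial center and infinite
Gelfand--Kirillov dimension.

The closest results concern enveloping algebras of infinite-dimensional
Lie algebras. Proper quotients were shown to have polynomial growth by
Iyudu and Sierra for the Witt algebra \cite{IS}, and by Biswal and Sierra
for affine algebras at fixed level \cite{BS}. Ideals in the enveloping
algebras of loop algebras are the subject of a recent paper of Petukhov
and Sierra \cite{PS}.

For Yangians, a family of proper quotients is provided by truncation.
Ragoucy and Sorba obtained finite $\cw$-algebras as quotients of the
Yangian of type $A$ \cite{RS}. Briot and Ragoucy showed that these
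quotients are defined by cutting the generating matrix $T(u)$ at a finite
order \cite{BR1}, and extended this to superalgebras \cite{BR2}. They
classified the finite-dimensional irreducible representations of the
$\cw$-algebras by lifting them to the Yangian. Truncation was later
developed for shifted Yangians \cite{BK1,BK2,KWWY}. In particular,
Hernandez and Zhang proved that the irreducible modules of the category
$\mathcal O$ factor through truncations \cite{HZ}; see \cite{KLLPW} for
recent work on this category.

Here we use the lifting of \cite{BR1,BR2} in the opposite direction, as a
tool for the study of the Yangian itself. This is possible because
truncation turns out to be forced: in every proper prime quotient of
$Y(\g)$, the matrix $T(u)$ is a polynomial up to a central factor
(theorem \ref{thm.trunc}). No highest weight or finiteness assumption is
made. Sections \ref{s.Y} to \ref{s.prime} lead to this result. In
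section \ref{s.duflo} we deduce Duflo's theorem for $Y(\g)$ in all types,
and show that a non-zero primitive ideal comes from finitely many highest
weights (theorem \ref{thm.main}). In section \ref{s.A} we use
$\cw$-algebras to decide which highest weights give the same ideal of
$Y(sl(N))$ (theorem \ref{thm.A}). This last step is done in type $A$ only.
A counting lemma is proved in the appendix.

\section{Yangian\label{s.Y}}

\subsection{Introduction to $Y(\g)$}

Let $\alpha_i$ be the simple roots of $\g$, $\varpi_i$ the fundamental
weights, and $b_{ij}=(\alpha_i,\alpha_j)/2\in\mathbb Q$. The algebra
$Y=Y(\g)$ has generators $x^\pm_{i,r}$, $\xi_{i,r}$ ($r\geq0$). Besides
the Serre relations, they obey
\begin{align}
&[\xi_{i,r},\xi_{j,s}]=0,\quad
[\xi_{i,0},x^\pm_{j,s}]=\pm2b_{ij}\,x^\pm_{j,s},\quad
[x^+_{i,r},x^-_{j,s}]=\delta_{ij}\,\xi_{i,r+s},\label{rel1}\\
&[y_{r+1},x^\pm_{j,s}]-[y_r,x^\pm_{j,s+1}]
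=\pm b_{ij}(y_r\,x^\pm_{j,s}+x^\pm_{j,s}\,y_r),
\qquad y=\xi_i\mbox{ or }x_i^\pm.\label{rel2}
\end{align}
The generators with $r=0$ generate $U(\g)$, and $Y_\beta$ denotes the
subspace of adjoint weight $\beta$. The \emph{currents} are the series
\[
x_i^\pm(u)=\sum_{r\geq0}x^\pm_{i,r}u^{-r-1},\qquad
\xi_i(u)=1+\sum_{r\geq0}\xi_{i,r}u^{-r-1}
=\exp\sum_{r\geq0}t_{i,r}u^{-r-1}.
\]
By the PBW theorem \cite{Le}, $Y=Y^-\,\Gamma\,Y^+=Y^+\,\Gamma\,Y^-$, where
$Y^\pm$ is generated by the $x^\pm_{i,r}$ and $\Gamma$ is the polynomial
algebra in the $t_{i,r}$.

For $q(z)=\sum q_kz^k$, put $x_j^\pm[q]=\sum q_k\,x^\pm_{j,k}$. The
relations between $\xi_i$ and $x^\pm_j$ take the form
\begin{equation}
\big[t_{i,r},x_j^\pm[q]\big]=\pm\,x_j^\pm[\theta_{ij,r}\,q],\qquad
\theta_{ij,r}(z)=\frac{(z+b_{ij})^{r+1}-(z-b_{ij})^{r+1}}{r+1}.
\label{tx}
\end{equation}

A character $\psi$ of $\Gamma$ is given by the series
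$\psi_i(u)=\psi(\xi_i(u))$. We call it \emph{rational} if they are all
expansions of rational functions. A highest weight vector of weight $\psi$
is killed by the $x^+_{i,r}$ and is an eigenvector of $\Gamma$ with
character $\psi$. We write $L(\psi)$ for the irreducible module generated
by such a vector.

We need the following estimates for the coproduct \cite{Kn,HZ}. The sums
run over the non-zero sums $\beta$ of positive roots.
\begin{equation}
\begin{aligned}
\Delta x_i^+(v)&\equiv x_i^+(v)\otimes1+\xi_i(v)\otimes x_i^+(v)
&&\mbox{mod }\textstyle\sum Y_{-\beta}\otimes Y_{\beta+\alpha_i},\\
\Delta x_i^-(v)&\equiv 1\otimes x_i^-(v)+x_i^-(v)\otimes\xi_i(v)
&&\mbox{mod }\textstyle\sum Y_{-\beta-\alpha_i}\otimes Y_{\beta},\\
\Delta \xi_i(v)&\equiv \xi_i(v)\otimes\xi_i(v)
&&\mbox{mod }\textstyle\sum Y_{-\beta}\otimes Y_{\beta}.
\end{aligned}\label{cop}
\end{equation}

\subsection{The matrix $T(u)$}

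We fix an index $j$ and put $d=b_{jj}$. Let $(\pi,V)$ be a fundamental
representation of $Y$ with lowest weight $-\varpi_j$. It is irreducible
and finite-dimensional. Let $w_0$ be its lowest weight vector, and
$f_0\in V^*$ the form which equals $1$ on $w_0$ and vanishes on the other
weight spaces. For $i\neq j$, the generators of index $i$ kill $w_0$. Those
of index $j$ generate from $w_0$ a two-dimensional module, and we choose
the spectral parameter of $V$ so that the modes $r\geq1$ act by zero on
it. Thus $\xi_j(v)w_0=(1-d/v)w_0$.

Let $\pi_u:Y\to\End(V)[u]$ be the shifted representation, which sends a
current $y(v)$ to $\pi(y(v-u))$. From the universal $R$-matrix
$\mathcal R(u)$ \cite{Dr1,GTW} one gets
\[
T(u)=(\pi\otimes\mathrm{id})\mathcal R(u)=1+\sum_{r\geq1}T^{(r)}u^{-r},
\qquad T_{f,w}=\langle f,T(u)w\rangle\in Y[[u^{-1}]].
\]
With $\Delta y=\sum y_{(1)}\otimes y_{(2)}$, the intertwining property of
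$\mathcal R(u)$ reads
\begin{equation}
\sum T_{f,\,\pi_u(y_{(1)})w}\;y_{(2)}
=\sum y_{(1)}\;T_{f\pi_u(y_{(2)}),\,w}.\label{inter}
\end{equation}
If $\sigma$ is the inverse of the antipode, we deduce
\begin{equation}
T_{f,w}\;y=\sum y_{(2)}\;T_{f\pi_u(y_{(3)}),\,\pi_u(\sigma y_{(1)})w}
\ \in\ \sum_{f',w'}Y[u]\;T_{f',w'}.\label{move}
\end{equation}
What matters in (\ref{move}) is that the coefficients are polynomial in
$u$.

Put $a=T_{f_0,w_0}$. This invertible series plays the part of $T^{11}(u)$
in type $A$, and of the series $A_j(u)$ of \cite{GKLO}. Let
$\ca\subset Y((u^{-1}))$ be the algebra generated by $Y[u]$ and the
shifted currents $x_i^\pm(u+c)$, $c\in\CC$.

\begin{prop}\label{p.gauss}
All the series $T_{f,w}\,a^{-1}$ belong to $\ca$.
\end{prop}
\prf
We first show that $aYa^{-1}\subset\ca$. Take $f=f_0$, $w=w_0$ in
(\ref{inter}). The terms omitted in (\ref{cop}) do not contribute, because
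elements of negative weight kill $w_0$, and $f_0\pi_u(y)=0$ for $y$ of
positive weight. We find that $a$ commutes with all the $\xi_i(v)$ and with
the $x_i^\pm(v)$, $i\neq j$. For the index $j$ we find
\begin{equation}
\begin{aligned}
(v-u)\,x_j^+(v)\,a&=(v-u-d)\,a\,x_j^+(v)+a^+,\\
(v-u)\,a\,x_j^-(v)&=(v-u-d)\,x_j^-(v)\,a+a^-,
\end{aligned}\label{ax}
\end{equation}
where $a^\pm$ are entries of $T(u)$, independent of $v$. Setting $v=u+d$ in
the first line and $v=u$ in the second gives $a^+=d\,x_j^+(u+d)\,a$ and
$a^-=d\,x_j^-(u)\,a$. The coefficients of $v^0$ in (\ref{ax}) now give
\[
a\,x^+_{j,0}\,a^{-1}=x^+_{j,0}-d\,x_j^+(u+d),\qquad
a\,x^-_{j,0}\,a^{-1}=x^-_{j,0}+d\,x_j^-(u).
\]
The other coefficients show that
$a\,x^\pm_{j,r+1}a^{-1}\in Y[u]+\CC[u]\,a\,x^\pm_{j,r}a^{-1}$. Hence
$aYa^{-1}\subset\ca$.

It remains to see that every $T_{f,w}$ lies in the bimodule
$B=Y[u]\,a\,Y[u]$. Take $f=f_0$ and $y=x^+_{i,r}$ in (\ref{inter}). The
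right hand side is $x^+_{i,r}T_{f_0,w}$. The left hand side is
$T_{f_0,\pi_u(x^+_{i,r})w}$ plus terms of $T_{f_0,w'}Y[u]$, where the weight
of $w'$ is at most that of $w$. Now $V=Y^+w_0$, and $\pi(x^+_{i,r})$ is a
$\CC[u]$-combination of the $\pi_u(x^+_{i,s})$. By induction on the weight,
$T_{f_0,w}\in B$ for all $w$.

Next take $y=x^-_{i,r}$, with $f$ supported on one weight space. The left
hand side of (\ref{inter}) is in $\sum_{w'}T_{f,w'}Y[u]$. The right hand
side is $T_{f\pi_u(x^-_{i,r}),w}$ plus terms of $Y[u]\,T_{f',w}$, where $f'$
is supported on a weight at most that of $f$. Since $V^*=f_0\,\pi(Y^-)$, a
second induction ends the proof.
\finprf

\subsection{Poisson Yangians}

Let $G$ be the simply connected group of $\g$, $N_\pm$ its standard
unipotent subgroups, and $\rho$ the half sum of the positive roots. We
write $G_1[[u^{-1}]]$ and $G_1[u^{-1}]$ for the formal and polynomial loops
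equal to $1$ at $u=\infty$. The Yangian has a filtration by
finite-dimensional spaces $F_nY$, in which $x^\pm_{i,r}$, $\xi_{i,r}$ and
$t_{i,r}$ have degree $r+1$. We use three known facts.

\begin{itemize}
\item[(F1)] $\gr Y$ is the Poisson algebra of functions on the
Poisson--Lie group $G_1[[u^{-1}]]$, and $G$ acts by conjugation. The
entries of $T^{(r)}$ lie in $F_rY$, and their symbols are the coefficients
of $u^{-r}$ in the matrix of a loop acting on $V$. The linearization of
$\gr Y$ at the unit is $S(\g[t])$, with its Lie--Poisson bracket and with
$\deg xt^r=r+1$ \cite{KWWY,IR}.
\item[(F2)] Consider $G_1[u^{-1}]$ as an open subset of the affine
Grassmannian. Its non-empty intersections with the orbits $Gr^\lambda$ are
symplectic leaves, of dimension $2\langle\rho,\lambda\rangle$ \cite{KWWY}.
\item[(F3)] The loops with values in $N_+$ form a subvariety of dimension
at most $\langle\rho,\lambda\rangle$ in such a leaf, and similarly for
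$N_-$ \cite{MV}.
\end{itemize}

Since $\g$ acts faithfully on $V$, the symbols of the entries of $T(u)$
generate $\gr Y$. Quotients of $Y$ will always carry the quotient
filtration.

\subsection{Truncated Yangians}

In $Y(gl(N))$, a scalar factor of $T(u)$ can be absorbed by an
automorphism. For $Y(\g)$ it has to be included in the definition.

\begin{defi}
Let $p\geq0$ and $\varphi(u)\in1+u^{-1}\CC[[u^{-1}]]$. The truncation ideal
$\ci_{p,\varphi}$ is generated by the coefficients of $u^{-r}$, $r>p$, in
the entries of $\varphi(u)T(u)$. A non-zero quotient of $Y$ is called
\emph{truncated} if it is a quotient of some $Y/\ci_{p,\varphi}$.
\end{defi}

Let $h\in\g$ be the sum of the positive coroots. Any quotient $R$ of $Y$ is
graded by the eigenvalues of $\mathrm{ad}\,h$, and so is $\gr R$. We write
$R_k$, $R_{>0}$, etc.\ for this grading.

\begin{prop}\label{p.half}
Let $R$ be truncated. Then $\gr R$ is finitely generated, so that $R$ is
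Noetherian and $D=\GK R$ is finite. The quotients of $\gr R$ by the ideal
generated by $(\gr R)_{>0}$, or by $(\gr R)_{<0}$, have Krull dimension at
most $D/2$. The quotient by both is finite-dimensional.
\end{prop}
\prf
The symbols of the $T^{(r)}$, $r>p$, vanish in $\gr R$. This gives the first
claim. It also shows that the variety $X$ of $\gr R$, which has dimension
$D$, consists of polynomial loops of bounded degree. As $X$ is a Poisson
subvariety, it is a finite union of the leaves (F2).

Suppose that the functions of positive weight vanish at a loop of $X$. Then
this loop takes its values in one of the two standard Borel subgroups. Its
component in the torus is a polynomial map from a line to a torus, hence is
equal to $1$. The bound $D/2$ thus follows from (F3), and the same holds
for negative weights. A loop satisfying both conditions is the unit.
\finprf

Since $\gr Y$ is not finitely generated, truncation ideals are non-zero.

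\section{Proper quotients of the Yangian}

In this section $I$ is a two-sided ideal with $0\neq I\neq Y$, and $R=Y/I$.

\subsection{Growth}

\begin{theo}\label{thm.growth}
$\dim F_nR$ is bounded by a polynomial in $n$. In particular, every proper
quotient of $Y$ has finite Gelfand--Kirillov dimension.
\end{theo}
\prf
$\gr I$ is a non-zero graded Poisson ideal of $\gr Y$. The terms of lowest
order at the unit of its elements span a non-zero Poisson ideal $\cp$ of
$S(\g[t])$. It is homogeneous both for the degree and for the number of
factors. These two operations preserve the dimension of the quotient in
each degree, and lemma \ref{l.count} applies to $\cp$.
\finprf

\begin{coro}\label{c.cartan}
For $n_0$ large enough, $I$ contains for each $i$ a non-zero element $H_i$
of $\CC[t_{i,1},\dots,t_{i,n_0}]$.
\end{coro}
\prf
Otherwise this polynomial algebra embeds in $R$, and $\dim F_nR$ grows at
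least like $n^{n_0}$.
\finprf

\subsection{Denominators for the currents}

For $H\in\Gamma$, let $H^{k,\pm}(z)\in\Gamma[z]$ be obtained by the
substitution $t_{i,r}\to t_{i,r}\pm\theta_{ik,r}(z)$. If
$H^{k,\pm}(z)=\sum_l\gamma_lz^l$, relation (\ref{tx}) gives
$H\,x^\pm_{k,s}=\sum_l x^\pm_{k,s+l}\,\gamma_l$ for all $s$. Therefore
\begin{equation}
H\in I\cap\Gamma\quad\Longrightarrow\quad
x_k^\pm(u)\,H^{k,\pm}(u)\in R[u].\label{denom}
\end{equation}
We shall have to multiply such denominators together. The next lemma
ensures that their products do not vanish in $R[u]$.

\begin{lem}\label{l.point}
There is a character $\chi$ of $\Gamma$, vanishing on $I\cap\Gamma$, with
the following property: for each $k$ and each sign, the polynomial
$\chi(H^{k,\pm}(z))$ is non-zero for some $H\in I\cap\Gamma$.
\end{lem}
\prf
Let $Z$ be the set of characters vanishing on $I\cap\Gamma$. It is not
empty, because $\Gamma/(I\cap\Gamma)$ is a non-zero commutative algebra of
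countable dimension over $\CC$. Suppose the lemma is false. Then for each
$\chi\in Z$ there are $k$ and a sign such that the character
\[
t_{i,r}\ \mapsto\ \chi(t_{i,r})\pm\theta_{ik,r}(z)
\]
lies in $Z$ for all $z\in\CC$.

Start from $\chi_0\in Z$. Choose $z_1,z_2,\ldots\in\CC$ algebraically
independent over the countable field generated by the $\chi_0(t_{i,r})$ and
the coefficients of the $H_i$ of corollary \ref{c.cartan}. Apply the above
step with $z=z_1$, then with $z=z_2$, and so on, and call $k_1,k_2,\ldots$
the indices which occur. We stop when some index $i$ has occurred $n_0$
times. Then $H_i$ vanishes at the point with coordinates
\begin{equation}
\chi_0(t_{i,r})+\sum_l\pm\,\theta_{ik_l,r}(z_l),\qquad 1\leq r\leq n_0.
\label{point}
\end{equation}
By the choice of the $z_l$, it vanishes there identically in the $z_l$. But
$\theta_{ii,r}$ has degree exactly $r$. So the Jacobian of (\ref{point})
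with respect to the $n_0$ variables $z_l$ with $k_l=i$ is a non-zero
multiple of a Vandermonde determinant. This forces $H_i=0$, a
contradiction.
\finprf

\subsection{Propagation of the denominators}

Let $M=Ym_0$ be a cyclic module, with a commuting action of a commutative
algebra $K$, written on the right. Let $\Sigma\subset K[u]$ be a
multiplicative set, stable under the shifts $u\to u+c$. We say that
$\gamma=\sum\gamma_ku^k\in\Sigma$ is a \emph{denominator} of the current
$y(u)$ at $m\in M$ if $y(u)\,m\,\gamma(u)\in M[u]$. This means
\[
\sum_k y_{s+k}\,m\,\gamma_k=0\qquad\mbox{for all }s\geq0.
\]

\begin{lem}\label{l.prop}
Assume that all the $x_i^\pm(u)$ have a denominator at $m_0$. Then for any
$A\in\ca$ and $m\in M[u]$, there is $\gamma\in\Sigma$ such that
$A\,m\,\gamma\in M[u]$.
\end{lem}
\prf
Let $M'$ be the subspace of the vectors at which all the currents
$x_i^\pm(u)$ and $\xi_i(u)$ have a denominator. If $\gamma^\pm$ are
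denominators of $x_i^\pm(u)$ at $m_0$, then
\[
\sum_{k,l}\xi_{i,s+k+l}\,m_0\,\gamma^+_k\gamma^-_l
=\sum_{k,l}[x^+_{i,s+k},x^-_{i,l}]\,m_0\,\gamma^+_k\gamma^-_l=0.
\]
Hence $m_0\in M'$.

Let $m\in M'$, let $\gamma$ be a common denominator of the currents at $m$,
and let $y,y'$ be two currents. Consider the polynomials
$\sum q_{kl}z^kz'^{\,l}\in K[z,z']$ such that
\[
\sum_{k,l}y_{s+k}\,y'_{s'+l}\,m\,q_{kl}=0\qquad\mbox{for all }s,s'\geq0.
\]
They form an ideal $\mathfrak b$, which contains $\gamma(z')$. If
$(y,y')=(x_i^\pm,x_{i'}^\mp)$, the last relation of (\ref{rel1}) shows that
$\gamma(z)\in\mathfrak b$. In all the other cases, (\ref{rel1}) and
(\ref{rel2}) provide a constant $c$ with
\[
y_{k+1}y'_l-y_ky'_{l+1}-c\,y_ky'_l=y'_ly_{k+1}-y'_{l+1}y_k+c\,y'_ly_k.
\]
On the right hand side $y$ acts first, so that
$\gamma(z)(z-z'-c)\in\mathfrak b$. Since $z-z'-c$ divides
$\gamma(z-c)-\gamma(z')$, we get $\gamma(z)\gamma(z-c)\in\mathfrak b$. In
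each case $y$ has a denominator at every $y'_s\,m$. Thus $M'$ is a
submodule, and $M'=M$.

This proves the lemma when $A$ is a shifted current, and it is clear for
$A\in Y[u]$. The series $A$ for which it holds for all $m$ are stable under
sums and products, since $\Sigma$ is multiplicative.
\finprf

Together with property \ref{p.gauss}, the lemma provides
$\gamma\in\Sigma$ such that
\begin{equation}
T_{f,w}\;\eta\in M[u]\quad\mbox{for all }f,w,\qquad\mbox{where }
\eta=a^{-1}m_0\,\gamma\in M((u^{-1})).\label{eta}
\end{equation}

\section{Prime quotients and truncated Yangians\label{s.prime}}

We recall some facts on a prime algebra $R$ \cite{BMM}. The bimodule maps
from non-zero ideals of $R$ to $R$ define a field $C$, the extended
centroid. It is the center of the Martindale ring of quotients, which
contains $RC$. An element of $RC$ which kills a non-zero ideal of $R$ is
zero. If $R$ has a faithful irreducible module $M$, then $C$ embeds in
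$\End_R(M)$. For $R$ of countable dimension, Dixmier's form of Schur's lemma
then gives $C=\CC$.

\begin{theo}\label{thm.trunc}
Let $P\neq0$ be a prime ideal of $Y$, and let $C$ be the extended centroid
of $R=Y/P$. There are $p\geq0$ and $\varphi(u)\in1+u^{-1}C[[u^{-1}]]$ such
that the entries of $u^p\varphi(u)T(u)$ belong to $RC[u]$. In particular,
$R$ is truncated if $P$ is primitive.
\end{theo}
\prf
Consider
\[
\cn=\{\eta\in R((u^{-1}))\ :\ T_{f,w}\,\eta\in R[u]\mbox{ for all }f,w\}.
\]
This space is stable under right multiplication by $R$. By (\ref{move}), it
is also stable under left multiplication.

We claim that $\cn\neq0$. Take $M=R$ and $m_0=1$. Let $K$ be the image of
$\Gamma$ in $R$, acting by right multiplication. With $\chi$ as in lemma
\ref{l.point}, let $\Sigma$ be the set of $\gamma\in K[u]$ such that
$\chi(\gamma)\neq0$ in $\CC[u]$. It is multiplicative, stable under shifts,
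and does not contain $0$. By (\ref{denom}) and lemma \ref{l.point}, the
hypothesis of lemma \ref{l.prop} holds. So (\ref{eta}) gives a non-zero
element $a^{-1}\gamma$ of $\cn$.

A non-zero $\eta\in\cn$ has the same degree in $u$ as the polynomial
$a\eta$. These degrees therefore have a minimum $p\geq0$. On the bimodule
of elements of $\cn$ of degree at most $p$, taking the coefficient of $u^p$
is an injective bimodule map. Its image is a non-zero ideal $\mathfrak a$.
Each lower coefficient is then a bimodule map $\mathfrak a\to R$, that is,
an element of $C$. Hence these elements of $\cn$ are the $u^p\varphi(u)\,r$,
$r\in\mathfrak a$, for one series $\varphi(u)\in1+u^{-1}C[[u^{-1}]]$.

It follows that the coefficients of the negative powers of $u$ in
$u^p\varphi(u)T_{f,w}$ kill $\mathfrak a$. They are therefore zero.
\finprf

\begin{coro}\label{c.rat}
If $\psi$ is rational, $Y/\Ann L(\psi)$ is truncated.
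\end{coro}
\prf
Let $m_0$ be the highest weight vector, and let $q\neq0$ be a polynomial
such that all the $q(u)\psi_i(u)$ are polynomials. By (\ref{rel1}), the
vectors $x_i^-[z^sq]\,m_0$ are killed by all the $x^+_{k,r}$. They are thus
zero in $L(\psi)$, and lemma \ref{l.prop} applies with $K=\CC$ and
$\Sigma=\CC[u]\setminus\{0\}$. Since $a$ commutes with $\Gamma$, it acts on
$m_0$ by a scalar series. So (\ref{eta}) gives a non-zero scalar series
$s(u)$ such that all the $s(u)T_{f,w}\,m_0$ are polynomial. By
(\ref{move}), the same holds on all of $L(\psi)$.
\finprf

This corollary is the counterpart, for our definition of truncation, of the
theorem of \cite{HZ} quoted in the introduction.

\section{Primitive ideals of $Y(\g)$\label{s.duflo}}

\subsection{Highest weight representations of truncated Yangians}

Let $R$ be truncated, and $D=\GK R$. We introduce the left and right modules
\[
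M^+=R/RR_{>0},\qquad M^-=R/R_{<0}R.
\]
By the PBW theorem, $RR_{>0}$ is the left ideal generated by the
$x^+_{i,r}$. Every highest weight $R$-module is thus a quotient of $M^+$.
Property \ref{p.half} gives
\begin{equation}
\dim F_nM^\pm=O(n^{D/2}).\label{upper}
\end{equation}

\begin{prop}\label{p.finite}
The set $\Psi$ of the $\psi$ such that $L(\psi)$ is an $R$-module is finite,
and its elements are rational. The module $M^+$ has finite length, and its
composition factors are among these $L(\psi)$.
\end{prop}
\prf
The grading of $R$ induces a decomposition $M^+=\bigoplus_{k\leq0}M^+_k$.
By property \ref{p.half}, $\gr M^+$ is a finitely generated commutative
algebra whose part of weight zero is finite-dimensional. Hence each $M^+_k$
is finite-dimensional. The space $M^+_0$ is a quotient algebra of $\Gamma$,
and $\Psi$ is the set of its characters. So $\Psi$ is finite.

The eigenvalues of $h$ on $M^+_k$ are among the $\psi(h)+k$, $\psi\in\Psi$.
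Thus $M^+$ is a sum of finite-dimensional generalized eigenspaces of $h$,
and the real parts of the eigenvalues are bounded above. Any non-zero
subquotient then contains a highest weight vector, whose weight is in
$\Psi$. So the length of $M^+$ is at most the total dimension of the
generalized eigenspaces for the values $\psi(h)$, $\psi\in\Psi$.

Finally, let $\psi\in\Psi$. The weight spaces of $L(\psi)$ are
finite-dimensional, so that $x_i^-[q]$ kills the highest weight vector for
some $q\neq0$. Applying the $x^+_{i,s}$, we see that $q(u)\psi_i(u)$ is a
polynomial.
\finprf

Nothing so far prevents $M^+$ from being zero. We exclude this by comparing
dimensions. The filtration used below comes from the Casselman--Jacquet
construction, which also underlies Ginzburg's proof of Duflo's theorem
\cite{Gi}.

\begin{prop}\label{p.big}
$M^+$ is non-zero, and $\GK M^+=D/2$.
\end{prop}
\prf
Let $\tilde R=\bigoplus_nF_nR\,\hbar^n$ be the Rees algebra. It is
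Noetherian. We call $n$ the degree, and keep subscripts for the weight under
$\mathrm{ad}\,h$. Put
\[
\tilde M^+=\tilde R/\tilde R\tilde R_{>0},\qquad
\tilde M^-=\tilde R/\tilde R_{<0}\tilde R,\qquad
J^k=\tilde R\,\tilde R_{\geq k}.
\]
One has $J^0=\tilde R$, and in each degree $J^k$ vanishes for large $k$.
Let $x\in\tilde R$ and $y\in\tilde R_k$. The product $xy$ lies in $J^k$, and
it lies in $J^{k+1}$ if $x\in\tilde R\tilde R_{>0}$ or
$y\in\tilde R_{<0}\tilde R$. Multiplication thus induces a surjection,
which preserves the degree,
\begin{equation}
\tilde M^+\otimes_{\CC[\hbar]}\tilde M^-\ \longrightarrow\
\bigoplus_{k\geq0}J^k/J^{k+1}.\label{surj}
\end{equation}

Decompose the graded $\CC[\hbar]$-modules $\tilde M^\pm$ into cyclic ones.
The quotients $\tilde M^\pm/\hbar\tilde M^\pm$ are those of property
\ref{p.half}. So there are $O(n^{D/2})$ summands generated in degree at
most $n$. Setting $\hbar=1$, we see that exactly $\dim F_nM^\pm$ of them are
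free. The other summands are killed by a fixed power of $\hbar$, because
the torsion submodule is finitely generated over $\tilde R$. Counting
dimensions in (\ref{surj}) up to degree $n$, we obtain
\[
\sum_{l\leq n}\dim F_lR\ \leq\ (n+1)\,\dim F_nM^+\,\dim F_nM^-+O(n^D).
\]
The left hand side is at least a positive multiple of $n^{D+1}$. With
(\ref{upper}), this shows that $\dim F_nM^+$ is at least a positive
multiple of $n^{D/2}$ for large $n$.
\finprf

\subsection{Duflo's theorem for Yangians}

\begin{theo}\label{thm.main}
{\bf Primitive ideals of $Y(\g)$}
\begin{itemize}
\item[(i)] For a prime ideal $P\neq0$ of $Y(\g)$, the following conditions
are equivalent:
\begin{itemize}
\item[(a)] $P$ is primitive;
\item[(b)] the extended centroid of $Y/P$ is $\CC$;
\item[(c)] $P$ contains a truncation ideal;
\item[(d)] $P=\Ann L(\psi)$ for some rational $\psi$.
\end{itemize}
\item[(ii)] $L(\psi)$ is faithful if and only if $\psi$ is not rational.
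Hence every primitive ideal, including $0$, is of the form $\Ann L(\psi)$.
\item[(iii)] If $P\neq0$ is primitive, then $Y/P$ is Noetherian, $P$
annihilates only finitely many $L(\psi)$, and $P$ is contained in only
finitely many prime ideals.
\end{itemize}
\end{theo}
\prf
We have recalled that (a) implies (b). Theorem \ref{thm.trunc} shows that
(b) implies (c), and (d) clearly implies (a).

Assume (c), and put $R=Y/P$, $D=\GK R$. By properties \ref{p.finite} and
\ref{p.big}, $M^+$ has a composition factor $L(\psi)$ of Gelfand--Kirillov
dimension $D/2$, and $\psi$ is rational. The quotient $R'=Y/\Ann L(\psi)$ of
$R$ is truncated. Applying (\ref{upper}) to $R'$, we get $\GK R'\geq D$. But
a proper quotient of the prime Noetherian algebra $R$ has dimension at most
$D-1$ \cite[chapter 3]{KL}. Hence $R'=R$, which is (d).

If $\psi$ is rational, $\Ann L(\psi)\neq0$ by corollary \ref{c.rat}.
Conversely, if $\Ann L(\psi)\neq0$, this ideal satisfies (c), and $\psi$ is
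rational by property \ref{p.finite}. This proves (ii).

A prime ideal containing a non-zero primitive ideal satisfies (c), hence
(d). So (iii) follows from properties \ref{p.half} and \ref{p.finite}.
\finprf

\section{$Y(sl(N))$ and finite $\cw$-algebras\label{s.A}}

\subsection{Representations of $\cw_p(N)$}

We now use the usual generating matrix $(T^{ik}(u))$ of $Y(gl(N))$, for which
we refer to \cite{Mo}. This algebra is the tensor product of its center and
of $Y(sl(N))$. There is a central series $\zeta(u)=1+O(u^{-1})$, whose
coefficients generate the center, such that the coefficients of
$\bar T^{ik}(u)=\zeta(u)^{-1}T^{ik}(u)$ generate $Y(sl(N))$.

Let $\cw_p(N)$ be the quotient of $Y(gl(N))$ by the relations
$T^{ik}_{(r)}=0$, $r>p$. For $p\geq1$ it is the finite $\cw$-algebra of
$gl(Np)$ for a nilpotent element with $N$ Jordan blocks of size $p$
\cite{RS,BR1,BK1}, and $\cw_0(N)=\CC$.

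Let $Q=(Q_1,\dots,Q_N)$ be monic polynomials of the same degree $p$. We
denote by $L(Q)$ the irreducible $Y(gl(N))$-module generated by a vector
killed by the $T^{ik}(u)$, $i<k$, on which $T^{ii}(u)$ acts by
$u^{-p}Q_i(u)$. As in \cite{BR1,BR2}, we realize it as a subquotient of a
tensor product of $p$ evaluation representations, which may now be
infinite-dimensional. It is therefore a $\cw_p(N)$-module.

The restriction of $L(Q)$ to $Y(sl(N))$ is $L(\psi)$, where $\psi_i$ is
$Q_{i+1}/Q_i$ up to an affine change of the variable. We say that $Q$ is
\emph{reduced} if no number is a root of all the $Q_i$. Each rational $\psi$
comes from exactly one reduced $Q$. We write $P(Q)$ for the annihilator of
$L(Q)$ in $Y(sl(N))$.

\begin{coro}
An irreducible representation of $Y(sl(N))$ is either faithful, or the
restriction of an irreducible representation of some $\cw_p(N)$.
\end{coro}
\prf
By theorem \ref{thm.main}, a non-zero kernel is some $P(Q)$. The center of
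$Y(gl(N))$ acts by scalars on $L(Q)$. So $Y(sl(N))/P(Q)$ is also the image
of $\cw_p(N)$ in $\End L(Q)$.
\finprf

\subsection{Classification of the primitive ideals}

Write $Q_i(u)=\prod_{k=1}^p(u+a_{ik}+i-1)$. For each class $c\in\CC/\ZZ$, we
form a word by listing the $a_{1k}$ which lie in $c$ in weakly increasing
order, then the $a_{2k}$ which lie in $c$ in weakly increasing order, and so
on. Let $\mathsf T_c(Q)$ be the Robinson--Schensted insertion tableau of
this word, with weakly increasing rows and strictly increasing columns.

We need three known results. Skryabin's equivalence attaches to each
primitive ideal $I$ of $\cw_p(N)$ a primitive ideal $I^\dagger$ of
$U(gl(Np))$.
\begin{itemize}
\item[(W1)] The map $I\mapsto I^\dagger$ is injective \cite{Lo1}.
\item[(W2)] If $I=\Ann L(Q)$, then $I^\dagger$ is the annihilator of the
irreducible $gl(Np)$-module whose $\rho$-shifted highest weight is
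$(a_{11},\dots,a_{1p},a_{21},\dots,a_{Np})$. Here each row is ordered so as
to increase weakly within each class \cite{Lo2,Br}.
\item[(W3)] Two irreducible highest weight $gl(Np)$-modules have the same
annihilator if and only if, for each class, the corresponding subwords of
their $\rho$-shifted weights have the same insertion tableau \cite{Jo,Br}.
\end{itemize}

\begin{theo}\label{thm.A}
{\bf Primitive ideals of $Y(sl(N))$}\\
The primitive ideals of $Y(sl(N))$ are $0$ and the non-zero ideals $P(Q)$,
with $Q$ reduced. For $Q$ and $Q'$ reduced,
\[
P(Q)=P(Q')\quad\Longleftrightarrow\quad
\mathsf T_c(Q)=\mathsf T_c(Q')\ \mbox{ for all }c\in\CC/\ZZ.
\]
\end{theo}
\prf
The first assertion is theorem \ref{thm.main}. If the tableaux agree, they
have the same total size $Np$. By (W1)--(W3), $L(Q)$ and $L(Q')$ have the
same annihilator in $\cw_p(N)$, and so $P(Q)=P(Q')$.

For the converse, we show that $P(Q)$ determines $p$ and the scalar series
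$\zeta_Q(u)$ by which $\zeta(u)$ acts on $L(Q)$. Let $E$ be the set of
$s\in\CC((u^{-1}))$ such that all the $s\,\bar T^{ik}(u)$ are polynomial
modulo $P(Q)$. It contains $s_Q=u^p\zeta_Q(u)$. If $s\in E$, the action on
the highest weight vector shows that all the $(s/s_Q)\,Q_i$ are polynomials.
Since $Q$ is reduced, the $Q_i$ generate the unit ideal of $\CC[u]$, so that
$s/s_Q$ is a polynomial. Thus $s_Q$ is the unique monic element of least
degree in $E$.

If $P(Q)=P(Q')$, the two modules therefore have the same $p$ and the same
central character. Their annihilators in $Y(gl(N))$, hence in $\cw_p(N)$,
coincide. By (W2) and (W3), the tableaux agree.
\finprf

\begin{rmk}\rm
Take $N=2$. If the $2p$ numbers $a_{ik}$ are pairwise incongruent modulo
$\ZZ$, the $\binom{2p}{p}$ ways of sharing them between the two rows give
one and the same primitive ideal. If they are all congruent, the tableau
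determines $Q$, and the ideal comes from a single highest weight.
\end{rmk}

\appendix

\section{Poisson ideals of $S(\g[t])$}

The following lemma is of the type proved in \cite{IS,BS}, and the idea of
counting the monomials which cannot be reduced is taken from there. We give
a proof, since we need the bound for the grading $\deg xt^r=r+1$.

\begin{lem}\label{l.count}
Let $\cp\neq0$ be a Poisson ideal of $S(\g[t])$, homogeneous for the degree
and for the number of factors. The dimension of the part of degree at most
$n$ of $S(\g[t])/\cp$ is bounded by a polynomial in $n$.
\end{lem}
\prf
Choose $m\geq1$ such that $\cp$ meets non-trivially
\[
S^m(\g[t])=\big(\g^{\otimes m}\otimes\CC[z_1,\dots,z_m]\big)^{\mathfrak S_m}.
\]
This space is a finitely generated module of rank $(\dim\g)^m$ over the ring
$\Lambda$ of symmetric polynomials. The element $xt^r$ acts on it by
$\sum_kz_k^r\,x^{(k)}$, where $x^{(k)}$ is $\mathrm{ad}\,x$ in the factor
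$k$. By Vandermonde's formula, each $x^{(k)}$ is a combination of these
operators over the field $\CC(z_1,\dots,z_m)$.

A vector of maximal weight in $\cp\cap S^m(\g[t])$ is thus killed by all the
$x^{(k)}$, with $x$ a positive root vector. It is equal to
$e^{\otimes m}F$, where $e$ is a highest root vector and
$0\neq F\in\Lambda$. The elements $ht^r$ multiply it by non-zero multiples
of the power sums, so that $\cp$ contains $\Lambda\,e^{\otimes m}F$. The
$\g[t]$-module generated by this space is a $\Lambda$-submodule contained in
$\cp$. Its span over $\CC(z_1,\dots,z_m)$ is stable under all the $x^{(k)}$,
so it has full rank. Hence
\[
\delta\cdot S^m(\g[t])\subset\cp
\]
for some non-zero homogeneous $\delta\in\Lambda$.

Let $(d_1\geq\dots\geq d_m)$ be the lexicographically largest exponent in
$\delta$, and put $\ell=d_1+1$. Call a monomial
$(y_1t^{s_1})\cdots(y_mt^{s_m})$ \emph{sparse} if $s_k-s_{k+1}\geq\ell$ for
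all $k<m$ and $s_m\geq\ell$. In that case the numbers $s_k-d_k$ are
non-negative and strictly decreasing. The element
$\delta\cdot\prod_k(y_kt^{s_k-d_k})$ of $\cp$ is then a non-zero multiple of
the sparse monomial, plus monomials whose decreasing sequence of exponents
is lexicographically smaller. This order is compatible with products. Hence
$S(\g[t])/\cp$ is spanned by the monomials, in a fixed basis of $\g$, which
have no sparse factor.

The exponents of such a monomial are covered by $m$ intervals of $\ell$
consecutive integers. In degree at most $n$, there are at most $(n+1)^m$
choices for these intervals. Each choice leaves at most $m\ell\dim\g$
variables. The number of monomials is therefore at most
$(n+1)^{m+m\ell\dim\g}$.
\finprf

\end{document}
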